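\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\bg}{\mathbf g}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\bu}{\mathbf u}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}[1]{{}^t\!#1}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}

\title[Cancellation of factorials and the Subspace Theorem]{Cancellation of factorials and the Subspace Theorem for values of $G$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

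\begin{document}

\begin{abstract}
We carry out the cancellation of factorials on several widely separated scales at once. This allows the Roth--Schmidt method to be applied to values of arbitrary $G$-functions. Given $\eps,\delta>0$, we prove the Subspace Theorem with exponent $\eps$ for their values at all but finitely many fractions $a/b$ with $0<|a|\le b^{1-\delta}$. In particular, every transcendental hypergeometric $G$-function takes at these points irrational values whose irrationality exponent is at most $2+\eps$.

Bibliography: 23 titles.
\end{abstract}
\maketitle

\section{Introduction}

The irrationality exponent $\mu(\theta)$ of a real irrational $\theta$ is the supremum of those $\mu$ for which $|\theta-p/q|<q^{-\mu}$ has infinitely many solutions. It is never less than $2$. We begin with two situations in which it can be bounded from above.

\begin{example}
For algebraic $\theta$, Roth's theorem gives $\mu(\theta)=2$. More generally, let $L_1,\dots,L_n$ be linearly independent linear forms in $n$ variables with algebraic coefficients, and let $\eps>0$. By Schmidt's Subspace Theorem \cite{Sch}, the solutions of
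\begin{equation}\label{sub}
|L_1(x)\cdots L_n(x)|\le|x|^{-\eps},\qquad x\in\ZZ^n\setminus\{0\},\quad |x|=\max_j|x_j|,
\end{equation}
lie in finitely many proper subspaces of $\QQ^n$.
\end{example}

\begin{example}
Consider the generalized hypergeometric series
\begin{equation}\label{hyp}
f(z)=\sum_{j=0}^\infty\frac{(\alpha_1)_j\cdots(\alpha_\ell)_j}{(\beta_1+1)_j\cdots(\beta_\ell+1)_j}\,z^j,
\qquad \alpha_i,\beta_i\in\QQ,\quad \beta_i\ne-1,-2,\dots,
\end{equation}
where $(\alpha)_j=\alpha(\alpha+1)\cdots(\alpha+j-1)$. Zudilin \cite[Theorem 6]{Z} bounds $\mu(f(a/b))$ when the $\beta_i$ are distinct and the parameters satisfy four further conditions. For $|a|=b^{\vartheta}$ and $b\to\infty$ his bound becomes
\begin{equation}\label{old}
\mu\bigl(f(a/b)\bigr)\le1+\frac1{1-2\vartheta}+o(1),\qquad 0\le\vartheta<\tfrac12 .
\end{equation}
This is close to $2$ only for small $\vartheta$. It gives $4$ for $\vartheta=1/3$, and nothing for $\vartheta\ge1/2$.
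\end{example}

We shall see that the numbers of Example 2 behave asymptotically like those of Example 1, for every $\vartheta<1$.

\begin{definition}
For $0<\delta\le1$, let $\Xi_\delta$ be the set of irreducible fractions $\xi=a/b$, $b\in\NN$, with $0<|a|\le b^{1-\delta}$. A statement holds for \emph{almost all} $\xi\in\Xi_\delta$ if it has only finitely many exceptions, that is, if it holds once $b$ is large enough.
\end{definition}

A \emph{$G$-function} is a power series with algebraic coefficients that satisfies a linear differential equation over $\overline\QQ(z)$ and has the following property: the conjugates and the common denominator of its first $l$ coefficients grow at most geometrically with $l$. The $G$-functions form a ring closed under differentiation. Throughout, $\KK\subset\RR$ is a number field of degree $\kappa$.

\begin{definition}
A column $\bg=\tr{(g_1,\dots,g_m)}$ of $G$-functions in $\QQ[[z]]$, with $m\ge2$ and $g_1=1$, is a \emph{basic collection} if its entries are linearly independent over $\QQ(z)$ and
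\begin{equation}\label{sys}
\bg'=Q\bg
\end{equation}
for a matrix $Q$ over $\QQ(z)$. We put $\Gamma(\xi)=\KK g_1(\xi)+\dots+\KK g_m(\xi)$.
\end{definition}

Any finitely many $G$-functions in $\KK[[z]]$ lie in the $\KK(z)$-span of a basic collection. Indeed, their components in a basis of $\KK$ over $\QQ$ are $G$-functions. It suffices to choose a maximal independent set among $1$, $\log(1-z)$, these components and their derivatives. The values of the given functions then lie in $\Gamma(\xi)$ for almost all $\xi$.

Our main result (Theorem 1 in \S7) is as follows. \emph{Given $\bg,\KK,n,\eps,\delta$, for almost all $\xi\in\Xi_\delta$ the assertion of Example 1 about \eqref{sub} holds for all linearly independent forms with coefficients in $\Gamma(\xi)$.} Theorem 2 deduces a lower bound for linear forms in values of $G$-functions, in terms of the product of the coefficients. Theorem 3 replaces \eqref{old} by
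\begin{equation}\label{new}
\mu\bigl(f(a/b)\bigr)=2+o(1),\qquad 0\le\vartheta<1,
\end{equation}
for every series \eqref{hyp} that is not an algebraic function.

\section{Earlier results and the method}

The study of values of $G$-functions was proposed by Siegel \cite{Si}. Galochkin \cite{Ga} introduced the condition of cancellation of factorials, and D.~V. and G.~V.~Chudnovsky \cite{CC} proved that it always holds. Irrationality and independence of the values at small rational points were established in \cite{Ga,Bo,Ch,CC,An}. We claim no novelty for qualitative statements of this kind. Our concern is the exponent.

G.~V.~Chudnovsky \cite{Ch} announced estimates with almost optimal exponents, based on graded Pad\'e approximations, for $b$ larger than a high power of $|a|$. Zudilin \cite{Z96} proved the bound $\mu\le2+\eps$ at such points for systems of order two, and for higher orders under a hypothesis of algebraic independence. The estimate \eqref{old} is an application of that work. For $E$-functions the independence hypothesis was removed by Fischler and Rivoal \cite{FR}, whose zero estimate is used in \cite{Ch26} for powers of logarithms of numbers close to $1$. Approximations to $G$-values with restricted denominators are treated in \cite{FR2}, and explicit Pad\'e approximations to \eqref{hyp} in \cite{DHK}.

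In 2026 the equality $\mu=2$ was proved for $\pi$ \cite{OA}, and then for logarithms of rational numbers \cite{LJZ,Ch26}. Periods of elliptic curves with complex multiplication are treated in \cite{CC26}. These proofs use a group law to turn one good approximation into many, and a general $G$-function offers no such law. We know of no earlier result giving \eqref{new} for a fixed $\vartheta>0$, or the Subspace Theorem, for general $G$-functions.

Our proof follows the plan of Schmidt's \cite[Ch.~VI]{Sch}, with two additional ingredients from earlier work. From graded Pad\'e approximations \cite{Ch,Z96} we take auxiliary variables that move according to the adjoint system. From \cite{OA} we take the idea of truncating a series at a different order in each block of variables, which does not disturb a weighted order of vanishing. In \S3 this gives a cancellation of factorials whose cost does not depend on the ratios of the scales. The main new step is the multiplicity estimate of \S4, which turns the large denominator of $\xi$ into an advantage.

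We write $E$ for an identity matrix, and $\|P\|$ for the sum of the absolute values of the coefficients of a polynomial or of a polynomial matrix. The letter $C$ stands for positive constants that are \emph{independent of $\xi$}, of the linear forms, and of the large parameters $l,T,T_i,X$. Constants implied by $\ll$ and $O(\,\cdot\,)$ may depend on $\xi$ and on the forms, but not on the large parameters.

\section{Cancellation of factorials on several scales}

Consider a system $y'=S(z)y$ of size $r$ over $\QQ(z)$. Choose a nonzero $D\in\ZZ[z]$ such that $DS$ has entries in $\ZZ[z]$, and let $\nu\ge1$ bound the degrees of $D$ and $DS$. Define $S^{[j]}$ by $d^jy/dz^j=S^{[j]}y$, so that every solution satisfies
\[
y(z+t)=Y(z,t)y(z),\qquad Y(z,t)=\sum_{j\ge0}\frac{S^{[j]}(z)}{j!}t^j .
\]
The matrices $S_j=D^jS^{[j]}$ obey $S_{j+1}=DS_j'-jD'S_j+S_j\,DS$. Hence
\begin{equation}\label{size}
\deg S_j\le\nu j,\qquad\|S_j\|\le C^{j+1}j!\,.
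\end{equation}
The system \emph{admits cancellation of factorials} if there are positive integers $\psi_l\le C^l$ such that $\psi_lS_j/j!$ has entries in $\ZZ[z]$ for all $j\le l$. By the Chudnovskys' theorem (\cite{CC}, \cite[Ch.~VI]{An}), the system \eqref{sys} of any basic collection has this property.

\begin{lemma}\label{adj}
If $y'=Sy$ admits cancellation of factorials, then so does the adjoint system $y'=-\tr Sy$, with the same $D$ and $\psi_l$.
\end{lemma}

\begin{proof}
For the adjoint system, $Y$ is replaced by the transpose of $Y(z,t)^{-1}=Y(z+t,-t)$. The coefficient of $t^j$ in the latter matrix is
\[
\sum_{i=0}^j\frac{(-1)^i}{(j-i)!}\,\frac{d^{j-i}}{dz^{j-i}}\frac{S^{[i]}}{i!}.
\]
Since $D(z+D(z)t)\in D(z)(1+t\ZZ[z,t])$, the operator $\frac1{h!}\frac{d^h}{dz^h}$ maps $D^{-i}\ZZ[z]$ into $D^{-i-h}\ZZ[z]$. The assertion follows.
\end{proof}

Until the end of \S4 we fix a system admitting cancellation of factorials, numbers $k,N\in\NN$, and $H>0$. The constants $C$ depend only on these data. Let $T_1,\dots,T_k\in\NN$, let $T$ be a common multiple of them, and put $d_i=T/T_i$. Take $k$ blocks $y^{(1)},\dots,y^{(k)}$ of $r$ variables each. We consider nonzero polynomials $P\in\ZZ[z,y^{(1)},\dots,y^{(k)}]$ with
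\begin{equation}\label{adm}
\deg_zP\le T,\qquad\deg_{y^{(i)}_j}P\le Nd_i,\qquad\|P\|\le e^{HT}.
\end{equation}

Let $\Omega\subset\CC^{1+kr}$ be the set where $D(z)\ne0$. For a point $\bp=(z_0,y_0)\in\Omega$ and a regular function $F$ on $\Omega$, we expand $F$ about the trajectory through $\bp$:
\[
F_\bp(t,v)=F\Bigl(z_0+t,\ \bigl(Y(z_0,t)y_0^{(i)}+v^{(i)}\bigr)_{i=1}^k\Bigr).
\]
Give $t$ the weight $1$ and each variable of the $i$th block the weight $T_i$. Write $\wt(s,\gamma)$ for the weight of the monomial $t^sv^\gamma$.

\begin{definition}
The \emph{index} $\ind_\bp F$ is the least weight of a monomial occurring in $F_\bp$. The \emph{index along the trajectory} $\ind^*_\bp F$ is defined in the same way, except that $t$ receives the weight $0$.
\end{definition}

The trajectories are the integral curves of the vector field
\[
\cD=\frac\partial{\partial z}+\sum_{i=1}^k\bigl(Sy^{(i)}\bigr)\cdot\frac\partial{\partial y^{(i)}}.
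\]
The coefficient of $t^sv^\gamma$ in $P_\bp$ is the value at $\bp$ of $\cD^s\partial_y^\gamma P/(s!\,\gamma!)$. The denominators of these functions may be as large as $e^{CT\log d_1}$, which is too much for us. The next lemma provides substitutes for them.

\begin{lemma}\label{canc}
Let $P$ satisfy \eqref{adm}. There are a positive integer $\psi\le e^{CT}$ and polynomials $P_{s\gamma}\in\ZZ[z,y]$ with the following properties.

\textup{(a)} $\deg_zP_{s\gamma}\le T+\nu s$, $\ \deg_{y_j^{(i)}}P_{s\gamma}\le Nd_i$, and $\sum_{s,\gamma}\|P_{s\gamma}\|\le e^{CT}$.

\textup{(b)} For each $\bp=(z_0,y_0)\in\Omega$, the terms of least weight in $P_\bp$ coincide with those in
$\sum_{s,\gamma}\psi^{-1}D(z_0)^{-s}P_{s\gamma}(\bp)\,t^sv^\gamma$.

\textup{(c)} For each $\bp\in\Omega$ we have $\ind_\bp P_{s\gamma}\ge\ind_\bp P-\wt(s,\gamma)$.
\end{lemma}

\begin{proof}
Let $Y_i$ be the part of $Y$ of degree at most $T_i$ in $t$. Put $\psi=\prod_i\psi_{T_i}^{rNd_i}$ and
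\[
\sum_{s,\gamma}P_{s\gamma}\,t^sv^\gamma=\psi\,P\Bigl(z+Dt,\ \bigl(Y_i(z,Dt)y^{(i)}+v^{(i)}\bigr)_{i=1}^k\Bigr).
\]
The matrix $\psi_{T_i}Y_i(z,Dt)$ has entries in $\ZZ[z,t]$. By \eqref{size}, its norm is at most $e^{CT_i}$ and its coefficient of $t^j$ has degree at most $\nu j$. The total degree of $P$ in the $i$th block is at most $rNd_i$, and $d_iT_i=T$. This gives (a) and the bound for $\psi$.

The sum in (b) arises from $P_\bp$ by the substitution
\begin{equation}\label{subst}
v^{(i)}\mapsto v^{(i)}-(Y-Y_i)(z_0,t)\,y_0^{(i)} .
\end{equation}
The added terms have weight greater than $T_i$, which proves (b).

Apply \eqref{subst} at a variable point. It shows that $P_{s\gamma}$ is a linear combination, with coefficients regular on $\Omega$, of the functions $\cD^{s'}\partial_y^{\gamma'}P$ with $\wt(s',\gamma')\le\wt(s,\gamma)$. On the expansions $F_\bp$, the operator $\partial/\partial y^{(i)}_j$ acts as $\partial/\partial v_j^{(i)}$, and $\cD$ acts as
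$\partial/\partial t+\sum_i(S(z_0+t)v^{(i)})\cdot\partial/\partial v^{(i)}$.
They therefore lower the index by at most $T_i$ and $1$ respectively. Multiplication by a regular function does not lower it. This proves (c).
\end{proof}

\section{A multiplicity estimate at points with a large denominator}

The multiplicity of an isolated zero of a system of equations is the dimension of the corresponding local algebra. We use two standard facts about complete intersections (see \cite[Chs.~7 and 10]{Fu}).

First, an isolated zero of multiplicity $M$ of $n$ holomorphic functions of $n$ variables splits under a small perturbation into zeros of total multiplicity $M$.

Second, let $Z$ be a component of codimension $n$ of the zero set of $n$ polynomials. Then there is a number $M$, the multiplicity along $Z$, with the following property. Let $\bq$ be a smooth point of $Z$ lying on no other component. The restriction of the system to any $n$-dimensional complex submanifold transversal to $Z$ at $\bq$ has multiplicity $M$ at $\bq$.

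The next lemma is a crude form of the geometric and arithmetic B\'ezout inequalities. The perturbation in its proof is in the spirit of Canny \cite{Ca}.

\begin{lemma}\label{bez}
Let $n\ge0$, $e_1,\dots,e_n\in\NN$ and $\rho=(n+1)^ne_1\cdots e_n$. Suppose that all polynomials below have degree at most $e_j$ in $y_j$, $j=1,\dots,n$.

\textup{(a)} An isolated zero of $F_1,\dots,F_n\in\CC[y_1,\dots,y_n]$ has multiplicity at most $\rho$.

\textup{(b)} Let $F_0,\dots,F_n\in\ZZ[\bu,z,y_1,\dots,y_n]$ have norms at most $L$, where $L\ge2$. Replace the variables $\bu$ by algebraically independent complex numbers. If the resulting system has an isolated zero of multiplicity $M$ whose $z$-coordinate is an irreducible fraction $a/b$, then
\[
M\log b\le(n+2)^2\rho\log L .
\]
\end{lemma}

\begin{proof}
Consider the relations
\begin{equation}\label{rel}
y_j^{(n+1)e_j}=\lambda F_j,\qquad j=1,\dots,n.
\end{equation}
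Assign to $y_j$ the degree $1/e_j$, and to all other variables the degree $0$. The left sides are pairwise coprime monomials of degree $n+1$, and the right sides have degree at most $n$. Hence the quotient by \eqref{rel} is a free module over the ring of polynomials in the remaining variables. A basis consists of the $\rho$ monomials $y^\alpha$ with $\alpha_j<(n+1)e_j$. For large $\lambda\in\CC$, the system \eqref{rel} is a small perturbation of $F_1=\dots=F_n=0$. This gives (a).

For (b), let $\Delta\in\ZZ[\bu,z,\lambda,\eta]$ be the determinant of multiplication by $\eta-F_0$ on this module. It is monic in $\eta$, and so it is nonzero. The polynomial $F_0y^\alpha$ has degree at most $n(n+2)$. Each use of \eqref{rel} lowers the degree of a monomial by at least $1$ and multiplies the norm by at most $L$. So each column of the matrix has norm at most $1+L^{(n+1)^2}$, and $\|\Delta\|\le L^{(n+2)^2\rho}$.

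Put $\lambda=1/\zeta$ and $\eta=\zeta^K$, where $K>\deg_\lambda\Delta$. After division by a power of $\zeta$, the determinant tends, as $\zeta\to0$, to a nonzero $\Delta_0\in\ZZ[\bu,z]$. This limit is the coefficient in $\Delta$ of a single monomial in $\lambda,\eta$.

Now give $\bu$ its numerical values. For small $\zeta\ne0$, the system formed by \eqref{rel} and $F_0=\eta$ has zeros of total multiplicity $M$ near the given zero. Its coordinate ring is the cokernel of our matrix over $\CC[z]$. By the Smith normal form, $\Delta$ has at least $M$ roots $z$ near $a/b$, counted with multiplicity. Hurwitz's theorem shows that $\Delta_0$ vanishes at $z=a/b$ to order at least $M$. By algebraic independence and Gauss's lemma, $(bz-a)^M$ divides $\Delta_0$ in $\ZZ[\bu,z]$. Thus $b^M\le\|\Delta_0\|\le\|\Delta\|$.
\end{proof}

The chain of subvarieties in the next proof is the usual one in zero estimates and in the product theorem \cite{Ph,Fa}. The first of the two cases is close to the comparison of normal bases in \cite[\S2.1]{OA}.

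\begin{lemma}\label{mult}
There is a constant $C_*$, depending only on the system and on $k,N,H$, with the following property. Let $P$ satisfy \eqref{adm} with $\min_iT_i>C_*$. Let $\bp=(a/b,y_0)\in\Omega$, where $a/b$ is irreducible and $\log b>C_*$. Then
\[
\ind_\bp P\le\ind_\bp^*P+T .
\]
\end{lemma}

\begin{proof}
Put $R=kr$ and $\sigma=\ind^*_\bp P$. Number the variables as $y_1,\dots,y_R$, and write $d(j)=d_i$ if $y_j$ belongs to the $i$th block. For $l=0,\dots,R+1$, put
\[
\sigma_l=\sigma+\frac{lT}{R+1},\qquad Z_l=\{\bq\in\Omega:\ind_\bq P>\sigma_l\}.
\]
By Lemma \ref{canc}(b), $Z_l$ is the zero set in $\Omega$ of the $P_{s\gamma}$ with $\wt(s,\gamma)\le\sigma_l$. Some derivative $\partial_y^\gamma P$ of weight $\sigma$ does not vanish identically on the trajectory through $\bp$. Hence $Z_0$ does not contain the germ of this trajectory.

Suppose that the assertion fails, so that $\bp\in Z_{R+1}$. Choose nested irreducible components of $Z_{R+1}\subset\dots\subset Z_0$ passing through $\bp$. Their $R+2$ dimensions lie between $0$ and $R$. So there is a common component $Z\ni\bp$ of some $Z_l$ and $Z_{l+1}$. Let $n+1$ be its codimension. The field $\cD$ is not tangent to $Z$ at a general point. Otherwise it would preserve the ideal of $Z$, and $Z$ would contain the germ of the trajectory through $\bp$.

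Let $F_0,\dots,F_n$ be linear combinations of the $P_{s\gamma}$ with $\wt(s,\gamma)\le\sigma_l$, taken with algebraically independent complex coefficients. Each $F_j$ cuts properly every component of the zero set of its predecessors in $\Omega$ that is not contained in $Z_l$. Therefore $Z$ is a component of the zero set of $F_0,\dots,F_n$. Let $M$ be the multiplicity along it.

Choose a set $J$ of $n$ indices such that $\cD$ and the $\partial/\partial y_j$, $j\in J$, form a basis of the normal space to $Z$ at a general point $\bq$. Setting $v_j=0$ for $j\notin J$ in the expansions $(F_i)_\bq$ restricts the $F_i$ to a submanifold transversal to $Z$. Since $\bq\in Z_{l+1}$, Lemma \ref{canc}(c) shows that these expansions contain no monomial of weight at most $T/(R+1)$. Count the monomials to which each of the $n+1$ variables contributes weight at most $T/(R+1)^2$. They are linearly independent in the local algebra, so
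\begin{equation}\label{low}
M\ge(R+1)^{-2(n+1)}\,T\prod_{j\in J}d(j).
\end{equation}

\emph{Case 1: $z$ is not constant on $Z$.} Then the $\partial/\partial y_j$ span the normal space at a general point. So $J$ can be extended by one index $j_0$ to give a basis of it consisting of such vectors. Fix $z$ and the $y_j$ with $j\notin J\cup\{j_0\}$. Lemma \ref{bez}(a) gives $M\le C\,d(j_0)\prod_{j\in J}d(j)$. By \eqref{low}, $T/d(j_0)\le C$. But $T/d(j_0)$ is one of the $T_i$.

\emph{Case 2: $z=a/b$ on $Z$.} Then the tangent space of $Z$ at $\bq$ and the $\partial/\partial y_j$, $j\in J$, span the hyperplane $dz=0$. Thus the $y_j$ with $j\notin J$ are local coordinates on $Z$, and fixing them defines a transversal subspace. Move $\bq$ slightly so that these coordinates, together with the coefficients of the combinations $F_i$, are algebraically independent. Take all of them as $\bu$ in Lemma \ref{bez}(b). By Lemma \ref{canc}(a),
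\[
M\log b\le CT\prod_{j\in J}d(j).
\]
Now \eqref{low} gives $\log b\le C$.

Both cases are impossible if $C_*$ is large enough.
\end{proof}

\section{Linear independence and an inequality of Liouville type}

This section uses the classical method of Siegel, Galochkin and Bombieri \cite{Si,Ga,Bo}. For an inequality similar to Lemma \ref{liou} in the case of $E$-functions, see \cite{AF}. We include proofs because we need an exponent that does not depend on $\xi$. From now on $\bg$ is a basic collection, $\delta$ is fixed, and $D,\nu,\psi_l$ refer to the system \eqref{sys}.

\begin{lemma}\label{forms}
For almost all $\xi\in\Xi_\delta$ and all sufficiently large even $l$, there are $m$ linearly independent vectors $q\in\ZZ^m$ such that
\[
|q|\le W,\qquad|q\cdot\bg(\xi)|\le W^{1-\delta m/4},\qquad\text{where } W=b^{2l}.
\]
\end{lemma}

\begin{proof}
Siegel's lemma provides a nonzero $p\in\ZZ[z]^m$ of degree less than $l$, with $\|p\|\le e^{Cl}$ and $\ord_0(p\cdot\bg)\ge(m-\frac12)l$. For $j\le l/(2\nu)$, put
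\[
p_j=\frac{\psi_jD^j}{j!}\Bigl(\frac d{dz}+\tr Q\Bigr)^jp
=\psi_jD^j\sum_{i=0}^j\frac{\tr Q^{[i]}}{i!}\,\frac{p^{(j-i)}}{(j-i)!}.
\]
These vectors have integer coefficients, degree at most $3l/2$, and norm at most $e^{Cl}$. For any solution $y$ of \eqref{sys} we have $p_j\cdot y=\psi_jD^j(p\cdot y)^{(j)}/j!$. In particular, $\ord_0(p_j\cdot\bg)\ge(m-1)l\ge ml/2$.

Having rational coefficients, the $g_j$ are linearly independent over $\CC(z)$ as well. Shidlovskii's lemma \cite[Ch.~3]{Sh} asserts that $\Delta=\det(p_0,\dots,p_{m-1})$ is nonzero as soon as $\ord_0(p\cdot\bg)-(m-1)l$ exceeds a constant depending on $\bg$. This is so for large $l$. Since $\|\Delta\|\le e^{Cl}$, Gauss's lemma gives $\ord_\xi\Delta\le Cl/\log b\le l/(4\nu)$ for almost all $\xi$.

We may assume that $D(\xi)\ne0$. If the $p_j(\xi)$ did not span $\QQ^m$, there would be a solution $y$ with $y(\xi)\ne0$ and $\ord_\xi(p\cdot y)>l/(2\nu)$. Then $\ord_\xi\Delta>l/(2\nu)-m$, which is impossible for large $l$. So $m$ of the integer vectors $q=b^{3l/2}p_j(\xi)$ are independent. They satisfy $|q|\le b^{3l/2}e^{Cl}$ and, by the Schwarz lemma, $|q\cdot\bg(\xi)|\le b^{3l/2}e^{Cl}|\xi|^{ml/2}$. It remains to use $|\xi|\le b^{-\delta}$ and $e^C\le b^{1/2}$.
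\end{proof}

For $h\ge0$, choose among the monomials of degree $h$ in $g_1,\dots,g_m$ a maximal set $\bg_h$ that contains $1$ and is independent over $\QQ(z)$. Let $m_h$ be its size, so that $m_0=1$ and $m_h\le(h+1)^m$. For $h\ge1$ it is a basic collection.

Let $\Gamma_h(\xi)$ be the $\KK$-span of the values at $\xi$ of all monomials of degree $h$, and put $n_h=\dim_\QQ\Gamma_h(\xi)$. Thus $n_0=\kappa$. For fixed $h$ and almost all $\xi$, the space $\Gamma_h(\xi)$ is spanned over $\KK$ by the entries of $\bg_h(\xi)$, and $n_h\le\kappa m_h$.

Choose $h_0$ with $(1-\frac\delta{8\kappa})^{h_0}(h_0+1)^m<1$. Then each of the inequalities
\begin{equation}\label{slow}
n_h-n_{h-1}\le\frac{\delta n_h}{8\kappa},\qquad m_h-m_{h-1}\le\frac{\delta m_h}{8\kappa}
\end{equation}
holds for some $h$ with $1\le h\le h_0$, since otherwise the sequence would grow too fast.

Fix a $\QQ$-basis of $\Gamma_h(\xi)$ containing $1$. Let $\Lambda_1,\dots,\Lambda_{n_h}$ be another basis. Suppose that the coordinates of $\Lambda_i$ have bounded denominators and are $\ll W_i$. In the determinant of these coordinates, we may replace the column belonging to $1$ by the column of the numbers $\Lambda_i$. This gives
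\begin{equation}\label{det}
1\ll W_1\cdots W_{n_h}\max_i\frac{|\Lambda_i|}{W_i}.
\end{equation}
Apply Lemma \ref{forms} to $\bg_h$, and multiply the numbers $q\cdot\bg_h(\xi)$ by the elements of a basis of $\KK$. We call the products \emph{small elements}. They span $\Gamma_h(\xi)$ over $\QQ$. Inserting a basis of small elements into \eqref{det} and letting $l\to\infty$, we obtain, for almost all $\xi$,
\begin{equation}\label{dim}
n_h\ge\delta m_h/4,\qquad1\le h\le h_0 .
\end{equation}

\begin{lemma}\label{liou}
Put $\omega=2\kappa(h_0+1)^m$. For almost all $\xi\in\Xi_\delta$, all $n$ and all $\theta\in\Gamma(\xi)^n$, we have $|u\cdot\theta|\gg|u|^{-\omega}$ whenever $u\in\ZZ^n$ and $u\cdot\theta\ne0$. The implied constant depends on $\xi$ and $\theta$.
\end{lemma}

\begin{proof}
Take $h$ satisfying the first inequality in \eqref{slow}, and put $\rho=\delta m_h/8$. Multiply a fixed basis of $\Gamma_{h-1}(\xi)$ by $u\cdot\theta$. Complete the result to a basis of $\Gamma_h(\xi)$ by $n_h-n_{h-1}\le\rho$ small elements. Then \eqref{det} gives
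\[
1\ll|u|^{n_{h-1}}W^{\rho}\max\bigl(|u\cdot\theta|,W^{-2\rho}\bigr).
\]
Choose the least admissible $l$ for which $W^\rho$ exceeds a sufficiently large constant multiple of $|u|^{n_{h-1}}$. Then the maximum must be attained by its first term, and $|u\cdot\theta|\gg|u|^{-2n_{h-1}}$.
\end{proof}

\begin{lemma}\label{indep}
Let $f_1,\dots,f_n$ lie in the $\KK(z)$-span of $\bg$ and be linearly independent over the field of algebraic functions. Then $f_1(\xi),\dots,f_n(\xi)$ are linearly independent over $\KK$ for almost all $\xi\in\Xi_\delta$.
\end{lemma}

\begin{proof}
Take $h$ satisfying the second inequality in \eqref{slow}. Write
\[
(u_1f_1+\dots+u_nf_n)\,\bg_{h-1}=\mathsf M(z,u)\,\bg_h ,
\]
where the matrix $\mathsf M$ is linear in $u$ with coefficients in $\KK(z)$.

Let $\mathcal E$ be a finite extension of $\KK(z)$ and $u\in\mathcal E^n\setminus\{0\}$. The ring $\KK(z,\bg)\otimes_{\KK(z)}\mathcal E$ is a product of fields. Each factor is generated by $\KK(z,\bg)$ and a copy of $\mathcal E$ in the field of Puiseux series. By hypothesis $\sum u_jf_j$ is nonzero in each factor, so it is a unit. Hence $\mathsf M(z,u)$ has rank $m_{h-1}$.

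It follows that the set of pairs $(z,u)\in\CC\times\mathbb P^{n-1}$ at which the rank is smaller does not dominate the $z$-line. It therefore lies over finitely many values of $z$. At any other point $\xi$, a nontrivial relation $\sum u_jf_j(\xi)=0$ over $\KK$ yields $m_{h-1}$ independent relations among the entries of $\bg_h(\xi)$. Then $n_h\le\kappa(m_h-m_{h-1})\le\delta m_h/8$, contrary to \eqref{dim}.
\end{proof}

\section{The auxiliary polynomial}

Fix $n\ge2$ and $0<\eps\le1$. Choose $k$ so large that
\begin{equation}\label{k}
6\kappa k\le e^{\eps^2k/8},\qquad\frac{\eps k}2\ge7+\frac{1+3\nu}\delta ,
\end{equation}
and put $N=km^2$. We use \S\S3 and 4 with blocks $y^{(i)}=(A^{(i)},x^{(i)})$, where $A^{(i)}$ is an $m\times m$ matrix and $x^{(i)}$ is a column of length $n$. The system is
\begin{equation}\label{big}
A'=-AQ,\qquad x'=0 .
\end{equation}
By Lemma \ref{adj}, it admits cancellation of factorials with the same $D$ and $\nu$ as \eqref{sys}. We always take $T_1\le\dots\le T_k$. Since $d_i\le d_1=T/T_1$, any factor $e^{O(d_1)}$ is at most $e^T$ once $T_1$ is large.

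Let $\Theta(y_1,\dots,y_m)$ be an $n\times n$ matrix of linear forms over $\KK$ whose determinant is not identically zero. Let $c_1,\dots,c_n$ be real numbers with
\begin{equation}\label{c}
c_1+\dots+c_n=0,\qquad|c_j|\le1 .
\end{equation}
Take $k$ further columns $w^{(i)}$ of $n$ variables. For a monomial $w^J=\prod_{i,j}(w_j^{(i)})^{J_{ij}}$, put $c(J)=\sum_{i,j}c_jT_iJ_{ij}$.

\begin{lemma}\label{aux}
There is $H$, depending only on $\bg$ and $k$, with the following property. If $T_1$ is large enough in terms of $\Theta$ and the fixed data, there is a nonzero $P\in\ZZ[z,y^{(1)},\dots,y^{(k)}]$ that satisfies \eqref{adm}, is homogeneous of degree $d_i$ in $x^{(i)}$, and is such that the coefficients of
\[
\cR(z,A,w)=P\Bigl(z,\bigl(A^{(i)},\,\Theta(A^{(i)}\bg(z))w^{(i)}\bigr)_{i=1}^k\Bigr)=\sum_J\cR_J(z,A)\,w^J
\]
obey, identically in the $A^{(i)}$,
\begin{equation}\label{ord}
\ord_{z=0}\cR_J+c(J)\ge-\eps kT/2 .
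\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde\bg^{(i)}$ be the part of $\bg$ of degree less than $2T_i$. Define $\tilde\cR$ like $\cR$, with $\tilde\bg^{(i)}$ in place of $\bg$ in the $i$th block. Since $\bg(0)\ne0$, the polynomial $\det\Theta(A^{(i)}\bg(0))$ is nonzero. Hence
\[
\Theta(A^{(i)}\bg)=\Theta(A^{(i)}\tilde\bg^{(i)})\,(E+z^{2T_i}G_i),
\]
where $G_i$ has entries in $\KK(A^{(i)})[[z]]$. Thus $\cR$ arises from $\tilde\cR$ by the substitution $w^{(i)}\mapsto w^{(i)}+z^{2T_i}G_iw^{(i)}$. Since $2+c_l\ge c_j$ for all $j,l$, this substitution does not decrease the quantity $s+c(J)$ attached to $z^sw^J$. So it suffices to satisfy \eqref{ord} for $\tilde\cR$.

Let $\mathcal J$ be the set of all $J$ with $\sum_jJ_{ij}=d_i$ for each $i$. We look for $P$ of degree less than $T$ in $z$ and less than $Nd_i$ in each entry of $A^{(i)}$. The number of unknown coefficients is $T|\mathcal J|\prod_i(Nd_i)^{m^2}$.

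For a uniformly random $J\in\mathcal J$, the $k$ quantities $\sum_jc_jJ_{ij}/d_i$ are independent and lie in $[-1,1]$. They have mean zero, by symmetry and \eqref{c}, and their sum is $c(J)/T$. By Hoeffding's inequality, the proportion of $J$ with $c(J)<-\eps kT/2$ is at most $e^{-\eps^2k/8}$. Only these $J$ impose conditions. For each of them at most $kT$ powers of $z$ are involved, and $\tilde\cR_J$ has degree less than $(N+1)d_i$ in each entry of $A^{(i)}$. Each equation over $\KK$ gives $\kappa$ equations over $\QQ$. By \eqref{k}, the ratio of the number of equations to the number of unknowns is at most
\[
\kappa k\,e^{-\eps^2k/8}(1+1/N)^{km^2}<1/2 .
\]

The norm and the common denominator of $\tilde\bg^{(i)}$ are at most $e^{CT_i}$, and $\tilde\bg^{(i)}$ enters with degree $d_i$. After clearing denominators, the equations therefore have integer coefficients bounded by $e^{CkT+O(d_1)}$, where $C$ depends only on $\bg$. There are at most $Te^{O(d_1)}$ unknowns. Siegel's lemma completes the proof.
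\end{proof}

We shall use Schmidt's generalization of Roth's lemma in the following form (\cite[Ch.~VI]{Sch}, \cite[Lemma 7.5.19]{BG}).

\emph{There is $\tau=\tau(k,n)\in(0,1)$ with the following property. Let $p\in\ZZ[x^{(1)},\dots,x^{(k)}]$ be nonzero and homogeneous of degree $d_i$ in $x^{(i)}$. Let $V_1,\dots,V_k\subset\QQ^n$ be hyperplanes with primitive integer normal vectors $u_i$. Suppose that
\[
d_{i+1}\le\tau d_i\quad(i<k),\qquad\log\|p\|+d_1\le\tau\min_id_i\log|u_i| .
\]
Then some derivative $\partial^\beta p$ with $\sum_i|\beta^{(i)}|/d_i\le1$ does not vanish identically on $V_1\times\dots\times V_k$.}

Here $|\beta^{(i)}|$ is the total order of differentiation in the $i$th block. So the conclusion says that the derivative has weight at most $T$.

Let $\xi\in\QQ$ with $D(\xi)\ne0$. Let $A(z)$ be the solution of $A'=-AQ$ near $\xi$ with $A(\xi)=E$. By \eqref{sys},
\begin{equation}\label{const}
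A(z)\bg(z)=\bg(\xi).
\end{equation}
Denote by $\sigma_0$ the least weight of a monomial in the matrix variables $U^{(i)}$ that occurs in
\begin{equation}\label{U}
P\Bigl(z,\bigl(A(z)+U^{(i)},x^{(i)}\bigr)_{i=1}^k\Bigr)
\end{equation}
with a coefficient not identically zero in $z$ and $x$. The number $\sigma_0$ can be large when the entries of $A(z)$ are algebraically dependent. It will cancel from the final estimate, and this is why we need no hypothesis of algebraic independence.

\begin{lemma}\label{nonv}
Let $P$ be as in Lemma \ref{aux}. For each $i$, let $V_i$ be a hyperplane spanned by integer vectors $x_{i1},\dots,x_{i,n-1}$, with primitive normal vector $u_i$. Suppose that $T_1$ is large enough in terms of $\xi$, and that
\begin{equation}\label{sep}
T_i\le\tau T_{i+1}\quad(i<k),\qquad\tau\log|u_i|\ge(H+1)T_i\quad(i\le k).
\end{equation}
Then there are integers $1\le\lambda_{il}\le kn$ such that, with $x_i=\sum_l\lambda_{il}x_{il}$ and $\bp=\bigl(\xi,(E,x_i)_{i=1}^k\bigr)$,
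\[
\ind^*_\bp P\le\sigma_0+2T .
\]
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the field generated over $\QQ$ by $z$ and the entries of $A(z)$. Let $P^*\in\mathcal F[x]$ be the nonzero coefficient of some monomial $U^\alpha$ of weight $\sigma_0$ in \eqref{U}. It is obtained by substituting $A(z)$ into $\partial_A^\alpha P/\alpha!$. The latter polynomial has integer coefficients, degree $O(d_1)$ in the matrix variables, and norm at most $e^{HT+O(d_1)}$.

Fix a transcendence basis $\bu$ of $\mathcal F$ containing $z$, and represent $\mathcal F$ faithfully by matrices over $\QQ(\bu)$, using multiplication on $\mathcal F$ itself. Then $z$ becomes $zE$, and the entries of $A(z)$ become fixed matrices with a common denominator in $\ZZ[\bu]$. Multiply $P^*$ by a power of this denominator with exponent $O(d_1)$. We get a nonzero matrix over $\ZZ[\bu,x]$ of norm at most $e^{HT+O(d_1)}$. Let $p\in\ZZ[x]$ be a nonzero coefficient of a monomial in $\bu$ in one of its entries. Then $p$ is homogeneous of degree $d_i$ in $x^{(i)}$, and $\log\|p\|+d_1\le(H+1)T$. If a derivative of $p$ is nonzero at a rational point, then so is the same derivative of $P^*$.

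By \eqref{sep} and the generalized Roth lemma, some derivative of $p$ of weight at most $T$ becomes a nonzero polynomial in the $\lambda_{il}$ under the substitution $x^{(i)}=\sum_l\lambda_{il}x_{il}$. Its degree in $\lambda_{il}$ is at most $d_i$. A nonzero polynomial of degree at most $d$ in one variable vanishes to order at most $d/(kn)$ at one of the points $1,\dots,kn$. Apply this to the $k(n-1)$ variables in turn. The further differentiations have total weight at most $T$. So some derivative of $P^*$ of weight at most $2T$ is a nonzero element of $\mathcal F$ at the resulting point $(x_1,\dots,x_k)$. This is the required inequality.
\end{proof}

\section{The Subspace Theorem for values of $G$-functions}

We say that a hyperplane of $\QQ^n$ is \emph{spanned from} a set $\Pi\subset\RR^n$ if it is spanned by $n-1$ points of $\Pi\cap\ZZ^n$.

\begin{lemma}\label{core}
Let $n\ge2$ and $0<\eps\le1$. For almost all $\xi\in\Xi_\delta$ the following holds. Let $\Theta_0$ be any invertible $n\times n$ matrix with entries in $\Gamma(\xi)$, and let $c_1,\dots,c_n$ satisfy \eqref{c}. Then only finitely many hyperplanes are spanned from at least one of the sets
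\[
\Pi(X)=\{\Theta_0w:\ |w_j|\le X^{-c_j-\eps},\ j=1,\dots,n\},\qquad X\ge1 .
\]
\end{lemma}

\begin{proof}
The numbers $k,N,H,\tau,\omega$, and the constant $C_*$ for the system \eqref{big}, do not depend on $\xi$, $\Theta_0$ or the $c_j$. Fix $r_0\in(0,1]$ such that $\bg$ is holomorphic for $|z|\le r_0$ and $D$ has no zeros with $0<|z|\le r_0$. For almost all $\xi$, Lemma \ref{liou} applies and
\begin{equation}\label{xi}
2|\xi|\le r_0,\qquad\log b>C_*,\qquad\frac{\tau\eps}{2\omega}\log\frac1{|\xi|}\ge H+1 .
\end{equation}
Suppose that for such a $\xi$ there are infinitely many hyperplanes. We shall show that $|\xi|\ge e^{-C}$, which leaves only finitely many $\xi\in\Xi_\delta$.

\smallskip
\emph{Step 1: the hyperplanes have large height.} Bounded values of $X$ give only finitely many hyperplanes, so arbitrarily large values of $X$ occur. Let $u$ be the primitive normal vector of a hyperplane spanned from $\Pi(X)$. The vector product of the spanning points is a nonzero integer multiple of $u$. Computing this product in the coordinates $w$, we find
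\[
|(\tr\Theta_0u)_j|\ll X^{c_j-(n-1)\eps},\qquad j=1,\dots,n .
\]
Suppose that $(\tr\Theta_0u)_j=0$ whenever $c_j\le0$. Then $u\cdot x=\tr\Theta_0u\cdot w$ tends to zero uniformly on $\Pi(X')$ as $X'\to\infty$. So for large $X'$ all integer points of $\Pi(X')$ lie in this one hyperplane, contrary to our assumption. Hence $0<|(\tr\Theta_0u)_j|\ll X^{-\eps}$ for some $j$. By Lemma \ref{liou}, $|u|\ge X^{\eps/(2\omega)}$ when $X$ is large.

\smallskip
\emph{Step 2: a nonzero coefficient.} Choose hyperplanes $V_1,\dots,V_k$ spanned from $\Pi(X_1),\dots,\Pi(X_k)$, and put $T_i=\lfloor\log X_i/\log(1/|\xi|)\rfloor$. We can do this with $T_1$ as large as we please and with $T_i\le\tau T_{i+1}$. By Step 1 and \eqref{xi}, the conditions \eqref{sep} hold.

Write $\Theta_0=\Theta(\bg(\xi))$, where $\Theta$ is a matrix of linear forms over $\KK$. Take $P$ from Lemma \ref{aux} and $\bp$ from Lemma \ref{nonv}. The integer points $x_i$ satisfy
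\begin{equation}\label{x}
|(\Theta_0^{-1}x_i)_j|\ll|\xi|^{(c_j+\eps)T_i},\qquad1+|x_i|\ll|\xi|^{(\eps-1)T_i}.
\end{equation}
Let $\Lambda\,t^sU^\alpha v^\beta$, $\Lambda\ne0$, be a term of least weight in
\[
P_\bp(t,U,v)=P\Bigl(\xi+t,\bigl(A(\xi+t)+U^{(i)},\,x_i+v^{(i)}\bigr)_{i=1}^k\Bigr).
\]
By Lemmas \ref{mult} and \ref{nonv}, its weight is at most $\sigma_0+3T$. The weight of $U^\alpha$ is at least $\sigma_0$, so $s\le3T$. By Lemma \ref{canc}(a) and (b), $b^{T+\nu s}\psi D(\xi)^s\Lambda$ is a nonzero integer. Since $b\le|\xi|^{-1/\delta}$, we obtain
\begin{equation}\label{lower}
|\Lambda|\ge e^{-CT}|\xi|^{(1+3\nu)T/\delta}.
\end{equation}

\emph{Step 3: this coefficient is small.} Suppose that
\begin{equation}\label{dom}
|z-\xi|\le\xi^2,\qquad|w_j^{(i)}|\ll|\xi|^{(c_j+\eps)T_i}.
\end{equation}
The matrix $A(z)$ is holomorphic and $O(1)$ on this disc. For any fixed matrices $A^{(i)}=O(1)$, the function $\cR_J(\,\cdot\,,A)$ is bounded by $e^{HT+O(d_1)}$ on the circle of radius $r_0$. By \eqref{ord}, its order at the origin is at least $o_J=\max(0,-c(J)-\eps kT/2)$, and $o_J\le kT$. Since $|z|\le2|\xi|$, the Schwarz lemma gives
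\[
|\cR_J(z,A)\,w^J|\le e^{HT+O(d_1)}\Bigl(\frac{2|\xi|}{r_0}\Bigr)^{o_J}|\xi|^{c(J)+\eps kT}\le e^{CT}|\xi|^{\eps kT/2}.
\]
There are $e^{O(d_1)}$ indices $J$. So $\cR(z,A(z)+U,w)$ satisfies a bound of the same form when all $|U^{(i)}|\le1$.

As a polynomial in $U$, this expression contains only monomials of weight at least $\sigma_0$. Indeed, it arises from \eqref{U} by substituting polynomials in $U$ for the $x^{(i)}$. Replace $U^{(i)}$ by $\zeta^{T_i}U^{(i)}$ and apply the Schwarz lemma in $\zeta$. Under the conditions \eqref{dom} we get
\begin{equation}\label{Rb}
|\cR(z,A(z)+U,w)|\le e^{CT}|\xi|^{\eps kT/2+2\sigma_0}\qquad\text{if }|U^{(i)}|\le\xi^{2T_i}.
\end{equation}

Now let $|t|\le\xi^2$ and $|U^{(i)}|,|v^{(i)}|\le\xi^{2T_i}$, and put $z=\xi+t$. By \eqref{const},
\[
\Theta_i:=\Theta\bigl((A(z)+U^{(i)})\bg(z)\bigr)=\Theta_0+O(\xi^{2T_i}).
\]
For large $T_1$ these matrices are invertible, and \eqref{x} gives
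\[
w^{(i)}:=\Theta_i^{-1}(x_i+v^{(i)})=\Theta_0^{-1}x_i+O\bigl(|\xi|^{(1+\eps)T_i}\bigr).
\]
These vectors satisfy \eqref{dom}, and $P_\bp(t,U,v)=\cR(z,A(z)+U,w)$. So \eqref{Rb} bounds $P_\bp$ on the whole polydisc. Cauchy's inequality yields
\begin{equation}\label{upper}
|\Lambda|\le e^{CT}|\xi|^{\eps kT/2+2\sigma_0-2(\sigma_0+3T)}=e^{CT}|\xi|^{(\eps k/2-6)T}.
\end{equation}
Comparing \eqref{lower} with \eqref{upper} and using \eqref{k}, we arrive at $|\xi|\ge e^{-C}$.
\end{proof}

What remains is Schmidt's argument from the geometry of numbers. We give it in full, to make clear that the exceptional set of $\xi$ does not depend on the forms.

\begin{lemma}\label{box}
Let $n\ge2$ and $0<\eps\le1$. For almost all $\xi\in\Xi_\delta$ the following holds. Let $L_1,\dots,L_n$ be any linearly independent forms in $n$ variables with coefficients in $\Gamma(\xi)$. Then only finitely many hyperplanes are spanned from the boxes $\{|L_j(x)|\le B_j,\ j=1,\dots,n\}$ such that, for some $X\ge1$,
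\[
X^{-1}\le B_j\le X,\qquad B_1\cdots B_n\le X^{-\eps}.
\]
\end{lemma}

\begin{proof}
Take an infinite sequence of distinct hyperplanes of this kind. Along it $X\to\infty$. After passing to a subsequence, $-\log B_j/\log X\to b_j\in[-1,1]$. The mean $\bar b$ of the $b_j$ is at least $\eps/n$. Put $c_j=(b_j-\bar b)/2$.

Let $L$ be the matrix of the forms and $\Theta_0$ its adjugate, whose entries lie in $\Gamma_{n-1}(\xi)$. If $x=\Theta_0w$, then $w_j=L_j(x)/\det L$. Far enough along the sequence, the points of the boxes therefore satisfy $|w_j|\le(X^2)^{-c_j-\eps/(4n)}$. This contradicts Lemma \ref{core} for the collection $\bg_{n-1}$ and the exponent $\eps/(4n)$.
\end{proof}

\begin{theorem}\label{main}
Let $\bg$ be a basic collection and $\KK$ a real number field. Let $n\ge2$, $\eps>0$ and $0<\delta\le1$. Then for all but finitely many $\xi\in\Xi_\delta$ the following holds. For any linearly independent linear forms $L_1,\dots,L_n$ in $n$ variables with coefficients in $\KK g_1(\xi)+\dots+\KK g_m(\xi)$, the nonzero integer solutions of
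\[
|L_1(x)\cdots L_n(x)|\le|x|^{-\eps}
\]
lie in finitely many proper subspaces of $\QQ^n$.
\end{theorem}

\begin{proof}
We may assume that $\eps\le1$. Let $x$ be a solution with $X=|x|$ large, and put $B_j=\max(|L_j(x)|,X^{-n})$. Then $X^{-n}\le B_j\ll X$ and $B_1\cdots B_n\ll X^{-\eps}$.

Let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of the box $|L_j|\le B_j$, attained at independent integer points $x_1,\dots,x_n$. We have $X^{-1}\ll\lambda_1\le1$ and $\lambda_n\ll X^n$. Minkowski's second theorem gives $\prod_j\lambda_jB_j\asymp1$, whence $\lambda_n\gg X^{\eps/n}$. So there is an index $l<n$ with
\[
\lambda_{l+1}>1,\qquad\lambda_l/\lambda_{l+1}\ll X^{-\eps/n^2}.
\]
The first inequality shows that $x$ lies in the span $V$ of $x_1,\dots,x_l$. It suffices to prove that there are finitely many possibilities for $V$.

We use Evertse's form of Davenport's lemma \cite[Lemma 7.5.29]{BG}. It states that, after a renumbering of the forms, there are points $x_i'\in x_i+\ZZ x_1+\dots+\ZZ x_{i-1}$ such that
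\[
|L_j(x_i')|\ll\min(\lambda_i,\lambda_j)B_j,\qquad i,j=1,\dots,n,
\]
with a constant depending only on $n$.

Put $h=n-l$, and let $I,J$ run over the $h$-element subsets of $\{1,\dots,n\}$. Let $L_I$ and $x_J'$ denote the corresponding exterior products, and $\lambda_I$ and $B_I$ the ordinary products. The $L_I$ are independent forms on $\bigwedge^h\RR^n$ with coefficients in $\Gamma_h(\xi)$, and
$|L_I(x_J')|\ll\min(\lambda_I,\lambda_J)B_I$.

Let $I_0=\{l+1,\dots,n\}$. The points $x_J'$ with $J\ne I_0$ lie in a box $|L_I|\le B_I'$, where
\[
B_I'\asymp\lambda_IB_I\quad(I\ne I_0),\qquad B'_{I_0}\asymp\lambda_{I_0}B_{I_0}\lambda_l/\lambda_{l+1}.
\]
Here $X^{-n(n+1)}\ll B_I'\ll X^{n(n+1)}$ and $\prod_IB_I'\ll X^{-\eps/n^2}$. Apply Lemma \ref{box} to the collection $\bg_h$ in dimension $\binom nh$, with $X^{2n^2}$ in place of $X$ and $\eps/(4n^4)$ in place of $\eps$. As $h$ runs from $1$ to $n-1$, this excludes a finite set of $\xi$ that does not depend on the forms.

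For the remaining $\xi$, the hyperplane spanned by the $x_J'$, $J\ne I_0$, belongs to a finite set. This hyperplane is the kernel of exterior multiplication by $x_1'\wedge\dots\wedge x_l'$, and so it determines $V$.
\end{proof}

\begin{theorem}\label{lin}
Let $f_1,\dots,f_n$ be $G$-functions with real algebraic coefficients, such that $1,f_1,\dots,f_n$ are linearly independent over the field of algebraic functions. Let $\eps>0$ and $0<\delta\le1$. Then, for all but finitely many $\xi\in\Xi_\delta$, the numbers $1,f_1(\xi),\dots,f_n(\xi)$ are linearly independent over $\QQ$, and
\begin{equation}\label{prod}
|x_0+x_1f_1(\xi)+\dots+x_nf_n(\xi)|>\prod_{j=1}^n\max(1,|x_j|)^{-1-\eps}
\end{equation}
for all but finitely many $x\in\ZZ^{n+1}$.
\end{theorem}

\begin{proof}
The coefficients of the $f_j$ lie in a real number field $\KK$, and the $f_j$ lie in the $\KK(z)$-span of a basic collection. Exclude the exceptional points of Lemma \ref{indep} for $1,f_1,\dots,f_n$, and those of Theorem \ref{main} in dimensions $2,\dots,n+1$ with exponent $\eps/2$. Then the form $L$ on the left of \eqref{prod} has no nontrivial rational zero.

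Suppose that \eqref{prod} fails for infinitely many $x$. Let $V\subset\QQ^{n+1}$ be a minimal subspace containing infinitely many of them. Since $|L(x)|\le1$ at these points, $V$ is not a line, and $|x|\ll\prod_{j\ge1}\max(1,|x_j|)$.

The forms $L,x_1,\dots,x_n$ are a basis of the linear forms on $\RR^{n+1}$. Hence $L$ and suitable $\dim V-1$ of the forms $x_1,\dots,x_n$ are independent on $V\otimes\RR$. At our points their product is at most
\[
|L(x)|\prod_{j=1}^n\max(1,|x_j|)\ll|x|^{-\eps}
\]
in absolute value. Theorem \ref{main}, applied in a basis of $V\cap\ZZ^{n+1}$, contradicts the minimality of $V$.
\end{proof}

By Dirichlet's theorem, the number $-1-\eps$ in \eqref{prod} cannot be replaced by any number greater than $-1$.

\section{Consequences for generalized hypergeometric functions}

Every series \eqref{hyp} is a $G$-function (\cite{Si}; see also \cite[\S6]{Z}). If it is not algebraic, then $1,f,\dots,f^n$ are linearly independent over the algebraic functions for every $n$. So Theorem \ref{lin} applies with $f_j=f^j$. The case $n=1$ reads as follows.

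\begin{theorem}\label{hg}
Let $f$ be a series \eqref{hyp} that is not an algebraic function, or more generally any transcendental $G$-function with real algebraic coefficients. Let $\eps>0$ and $0<\delta\le1$. There is $b_*=b_*(f,\eps,\delta)$ such that, for coprime integers $a,b$ with
\[
b>b_*,\qquad0<|a|\le b^{1-\delta},
\]
the number $f(a/b)$ is irrational and
\[
\Bigl|f\Bigl(\frac ab\Bigr)-\frac pq\Bigr|>q^{-2-\eps}
\]
for all $p\in\ZZ$ and all integers $q>q_*(f,a/b,\eps)$. In other words, $\mu(f(\xi))\to2$ as $\xi\to0$ in $\Xi_\delta$.
\end{theorem}

\begin{remark}
Compared with \cite[Theorem 6]{Z}, the range grows from $|a|<b^{1/2-\delta}$ to $|a|\le b^{1-\delta}$. The limiting exponent $1+1/(1-2\vartheta)$ is replaced throughout by its least possible value $2$. The conditions on the parameters are replaced by the transcendence of $f$. For instance, the choice $\alpha_i=\beta_i=1$, which gives the polylogarithm $\operatorname{Li}_\ell(z)/z$ and is excluded in \cite{Z}, is now allowed.
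\end{remark}

\begin{remark}
The hypothesis of transcendence cannot be dropped in this range. The function $(1-z)^{-1/2}$ has the form \eqref{hyp}, and it takes rational values at the points $(2u-1)/u^2$, which lie in $\Xi_{1/3}$ for large $u\in\NN$. For algebraic $f$, every irrational value $f(\xi)$ has exponent $2$ by Roth's theorem.
\end{remark}

\begin{remark}
One expects $\mu(f(\xi))$ to equal $2$ at each individual point. We do not prove this, because $b_*$ depends on $\eps$: the constant $C_*$ of Lemma \ref{mult} and the last condition in \eqref{xi} both depend on the number $k$ of blocks. As in Roth's theorem, the proof gives no way of computing $q_*$. In contrast to \cite{Z}, we also give no explicit value of $b_*$.
\end{remark}

\end{document}
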